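\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\reach}{\rightsquigarrow}
\newcommand{\E}{\mathbb{E}}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1:}}

\title{Incremental Topological Ordering in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that keeps the vertices of a directed graph in a topologically ordered list as arcs are inserted, and reports the first cycle. It takes $m\cdot e^{O(\log^{3/4}m\,\log\log m)}=m^{1+o(1)}$ expected time for any fixed sequence of $m$ insertions. The best previous bounds for maintaining a topological order were $\tilde O(m^{4/3})$ and $O(n^2\log n)$; almost-linear time was known for detecting a cycle, but not for maintaining an order. We also maintain a topological order of the strong components in $m^{1+o(1)}$ expected time. The algorithm guesses an order by solving static minimum-cost flow problems, repairs the guess by random sampling, and orders the few displaced vertices recursively.
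\end{abstract}

\section{Introduction}

A directed graph starts with no arcs and receives them one at a time. In the \emph{incremental cycle detection} problem we must report the first arc that closes a cycle. In the \emph{incremental topological ordering} problem we must also, until that happens, keep the vertices in an order in which every arc leads forward. We study the second problem in its explicit form: the vertices are stored in a linked list in topological order, and any two can be compared in $O(1)$ time.

Our terminology is as follows. The graph has $n$ vertices and eventually $m=\Omega(n)$ arcs, with no loops or parallel arcs. Until Section~\ref{sec:ext}, both numbers are given in advance. If $(u,v)$ is an arc, $u$ is a \emph{predecessor} of $v$ and $v$ is a \emph{successor} of $u$. The \emph{degree} of a vertex counts both its incoming and its outgoing arcs. We write $u\reach v$ if there is a path, possibly empty, from $u$ to $v$. We write $x^+$ for $\max\{x,0\}$ and $\lg$ for $\log_2$, and $\tilde O$ hides polylogarithmic factors. Our algorithms are always correct. Expected time bounds assume that the sequence of insertions does not depend on the algorithm's random choices.

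Haeupler et al.~\cite{HKMST} solved both problems in $O(m^{3/2})$ time and in $O(n^{5/2})$ time. Bender, Fineman, Gilbert, and Tarjan~\cite{BFGT} improved these bounds to $O(\min\{m^{1/2},n^{2/3}\}m)$ and $O(n^2\log n)$. Both papers also maintain the strong components in topological order. Using random sampling, Bernstein and Chechik~\cite{BC} obtained $\tilde O(m\sqrt n)$ expected time, and Bhattacharya and Kulkarni~\cite{BK} obtained $\tilde O(m^{4/3})$. Bernstein, Dudeja, and Pettie~\cite{BDP} extended the latter bound to strong components.

Chen, Kyng, Liu, Meierhans, and Probst Gutenberg~\cite{CKLMP} used a dynamic interior point method to detect cycles and maintain strong components deterministically in $m\cdot e^{O(\log^{167/168}m\,\log\log m)}$ time. For cycle detection, the incremental flow algorithm of Kyng et al.~\cite{KMPS} lowers $167/168$ to $20/21$. These algorithms maintain a circulation and do not produce an order. Chen et al.\ note that they do not know how to maintain a topological order with their techniques. To our knowledge, the best bounds for that problem have remained $\tilde O(m^{4/3})$ and $O(n^2\log n)$.

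We maintain a topological order in $m\cdot e^{O(\log^{3/4}m\,\log\log m)}$ expected time (Theorem~\ref{thm:main}). This is optimal to within a factor of $m^{o(1)}$, and it is a polynomial improvement whenever $m\le n^{2-\epsilon}$ for a constant $\epsilon>0$. For cycle detection alone it reduces the subpolynomial factor of~\cite{CKLMP,KMPS}, at the price of randomization.

Our approach is to guess an order and keep it for as long as it is nearly right. An \emph{inversion} of a guess is a pair $(u,v)$ such that $u\reach v$ but the guess puts $v$ before $u$. While a few vertices meet all the inversions, we leave most vertices where they were guessed to be, and we order the rest recursively. Once this fails, there are likely to be many disjoint inversions, and we use them to make a better guess. The key fact is that the guesses can be chosen so that only a near-linear number of inversions is used altogether.

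The one heavy tool we need for this is static minimum-cost flow, first solved in almost-linear time in~\cite{CKLPPS}. Van den Brand et al.~\cite{BCK} give a randomized algorithm that solves an $m$-arc instance with polynomially bounded integer costs and capacities exactly in $m\gamma(m)$ time, where
\[
\gamma(m)=e^{O(\log^{3/4}m\,\log\log m)}.
\]
Optimal dual potentials are distances in the residual graph, and these can be found in $\tilde O(m)$ expected time~\cite{BNW}. Since a primal--dual pair can be checked in linear time, we may assume that optimal potentials are always found, in $m\gamma(m)$ expected time.

Section~\ref{sec:guess} shows how to choose the guesses, and Section~\ref{sec:repair} shows how to repair a guess. Section~\ref{sec:main} combines the two. Section~\ref{sec:ext} gives some simple extensions, including an $n^{1+o(1)}$ bound on the number of vertex moves. Section~\ref{sec:scc} treats strong components, and Section~\ref{sec:conc} lists open problems.

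\section{A Flow-Based Algorithm for Guessing an Order}\label{sec:guess}

In this section we study a game on a set $V$ of $N\ge2$ vertices with a hidden total order. In each \emph{round} we present a \emph{guess}, which is a total order of $V$. An opponent answers with a nonempty set $M$ of vertex-disjoint pairs $(u,v)$ such that $u$ precedes $v$ in the hidden order but follows it in the guess. We want the total number of pairs received to be small.

When each answer is a single adjacent pair, $O(N\log N)$ rounds suffice~\cite{EK}. We need a large answer to give proportionally large progress, even though its pairs may all convey nearly the same information. To achieve this we place the vertices on a line and let each pair push its ends apart. A new pair pushes over longer and longer distances until it meets resistance, and a pair that has nearly finished pushing is weakened permanently. Adding and later discarding constraints in this way follows the cutting-plane method of Atkinson and Vaidya~\cite{AV}.

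Let $h=\lceil48\ln N\rceil$ and $q=24h$. A function $y:V\to[0,qN]$ is \emph{feasible} if $y(v)-y(u)\ge q$ for every pair $(u,v)$ received so far. The feasible functions form a compact convex set, which is nonempty because it contains $q$ times the position in the hidden order.

Each pair $e=(u,v)$ has a \emph{scale} $\ell(e)$, a power of two, and is either \emph{active} or \emph{retired}. Its \emph{stretch} is $t_e(y)=(y(v)-y(u))/\ell(e)$. Its \emph{penalty} is
\[
\sum_{i=1}^{q}(i-t_e(y))^+\quad\text{if it is active,}\qquad
\sum_{i=q-1}^{q}(i-t_e(y))^+\quad\text{if it is retired.}
\]
Let $\Phi(y)$ be the sum of the penalties. This is a convex function of $y$.

We maintain a feasible minimizer $y$ of $\Phi$, initially zero. Our guess lists the vertices in increasing order of $y$, with ties broken arbitrarily. We process an answer $M$ as follows.

\step{Step 1 (add pairs)} Make each pair in $M$ active, with scale $1$.

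\step{Step 2 (minimize)} Let $y$ be a feasible minimizer of $\Phi$.

\step{Step 3 (double scales)} Let $M'=\{e\in M:t_e(y)\ge q/2\}$. If $|M'|\ge|M|/2$, double the scale of each pair in $M'$ and go to Step 2.

\step{Step 4 (retire pairs)} Retire every active pair $e$, old or new, with $t_e(y)>q-2$.

\begin{lemma}\label{lem:round}
Every pair has its scale doubled at least once, and no scale exceeds $4N$. Each round executes Step 2 $O(\log N)$ times. Step 4 does not change $\Phi(y)$, and $y$ remains a feasible minimizer.
\end{lemma}
\begin{proof}
After the first execution of Step 2, feasibility gives $t_e(y)\ge q$ for all $e\in M$, so all their scales are doubled. A scale $\ell$ is doubled only if $q\ell/2\le qN$, so no scale exceeds $4N$. Thus a round has at most $|M|\lg(4N)$ doublings, and each return to Step 2 accounts for at least $|M|/2$ of them.

Step 4 deletes only terms that vanish in a neighborhood of $y$. Hence $y$ keeps its value and remains a local minimizer. By convexity it is a global one.
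\end{proof}

The \emph{gain} of a round is the amount by which it increases the minimum of $\Phi$ over the feasible set. The next lemma shows that the gain is large, and that it pays for every old active pair whose stretch changes much.

\begin{lemma}\label{lem:gain}
Consider a round with answer $M$ and gain $g$, and let $y_0$ be the minimizer before the round. Then $g\ge q^2|M|/16$. Furthermore, for each $y$ computed in Step 2, at most $g$ of the pairs $e$ that were active before the round satisfy $|t_e(y)-t_e(y_0)|\ge3$.
\end{lemma}
\begin{proof}
Let $\Phi_0$ be the total penalty of the old pairs before the round. Every $y$ computed in the round is feasible for the old pairs, so $\Phi_0(y)\ge\Phi_0(y_0)$. For the last $y$, more than half the pairs in $M$ have stretch less than $q/2$. Each of these has penalty at least $1+2+\dots+q/2\ge q^2/8$. This proves the first claim.

Doubling a scale cannot decrease a penalty at a feasible point, so the successive minima in the round do not decrease. Hence $\Phi_0(y)\le\Phi_0(y_0)+g$ for each $y$ computed. The midpoint $\bar y=(y+y_0)/2$ is feasible for the old pairs, so $\Phi_0(\bar y)\ge\Phi_0(y_0)$. Therefore
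\[
\Phi_0(y)+\Phi_0(y_0)-2\Phi_0(\bar y)\le g.
\]
By convexity, every term of every penalty contributes a nonnegative amount to the left side.

Suppose an old active pair has stretches $t$ and $t'\ge t+3$ at $y$ and $y_0$, in some order. Its stretch at $y_0$ is at most $q-2$, since it was not retired, so $0\le t\le q-2$. Thus its penalty includes the term with $i=\lceil t\rceil+1$. This term contributes $\min\{i-t,\,t'-i\}\ge1$. The second claim follows.
\end{proof}

We also need a fact about undirected graphs: a sequence of matchings cannot keep joining vertices that are far apart once a few earlier edges are deleted. The proof adapts the entropy potential that Khandekar, Khot, Orecchia, and Vishnoi~\cite{KKOV} used for the cut-matching game.

\begin{lemma}\label{lem:match}
Let $M_1,M_2,\dots$ be a finite sequence of matchings on $V$, and let $F_r\subseteq M_1\cup\dots\cup M_{r-1}$ for each $r$. Suppose the ends of each edge of $M_r$ are at distance greater than $2h$ in the undirected graph $G_r=(M_1\cup\dots\cup M_{r-1})\setminus F_r$. Then for every $\lambda\in(0,1/2]$,
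\[
\sum_r|M_r|\le32\lambda\sum_r|F_r|+\frac{8N\ln N}{\lambda}.
\]
\end{lemma}
\begin{proof}
Let $\rho=1/(16\ln N)$. Put on each vertex $x$ a token of color $x$, and process the matchings in order. Independently for each edge, with probability $\lambda$ swap the tokens at its ends. Whenever a token moves, independently with probability $\rho$ repaint it with the name of its new vertex. Let $H$ denote entropy in nats. The \emph{potential} is the sum over all vertices of the entropy of the color at that vertex. It starts at $0$ and never exceeds $N\ln N$.

Consider an edge $\{x,x'\}$ of $M_r$, and let $a$ and $b$ be the color distributions at $x$ and $x'$ just before $M_r$ is processed. The new distribution at $x$ is
\[
(1-\rho)\bigl((1-\lambda)a+\lambda b\bigr)+\rho\bigl((1-\lambda)a+\lambda\delta_x\bigr),
\]
where $\delta_x$ is concentrated on $x$. Pinsker's inequality gives
\[
H((1-\lambda)a+\lambda b)\ge(1-\lambda)H(a)+\lambda H(b)+\tfrac12\lambda(1-\lambda)\|a-b\|_1^2.
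\]
We combine this with the concavity of $H$ and add the symmetric bound for $x'$. The edge changes the potential by at least
\begin{equation}\label{eq:entropy}
(1-\rho)\lambda(1-\lambda)\|a-b\|_1^2-\rho\lambda\bigl(H(a)+H(b)\bigr)
\ \ge\ \frac\lambda4\|a-b\|_1^2-\frac\lambda8.
\end{equation}

Just before $M_r$ is processed, call a vertex \emph{bad} if, with probability greater than $1/8$, the token on it has crossed an edge of $F_r$. The expected number of such tokens is at most $2\lambda|F_r|$, so at most $16\lambda|F_r|$ vertices are bad.

The probability that the token on a given vertex has made more than $h$ moves since it was last painted is at most $(1-\rho)^h\le e^{-3}<1/8$. So if $x$ is not bad, then with probability at least $3/4$ its color is a vertex within distance $h$ of $x$ in $G_r$. The balls of radius $h$ around $x$ and $x'$ are disjoint. Hence $\|a-b\|_1\ge1$ unless $x$ or $x'$ is bad. Because $M_r$ is a matching, at most $16\lambda|F_r|$ of its edges have a bad end. Summing~\eqref{eq:entropy} gives
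\[
N\ln N\ge\frac\lambda8\sum_r|M_r|-4\lambda^2\sum_r|F_r|,
\]
and the lemma follows.
\end{proof}

\begin{theorem}\label{thm:guess}
Against any opponent, the guessing algorithm receives $O(N\log^5N)$ pairs in total.
\end{theorem}
\begin{proof}
Stop after any round. Let $P$ be the number of pairs received and $A$ the number still active. The sum $\Gamma$ of the gains equals the current value of $\Phi(y)$. An active pair has penalty at most $q^2$, and a retired pair has penalty at most $2q\le q^2/32$. By Lemma~\ref{lem:gain},
\[
q^2P/16\le\Gamma\le q^2A+q^2P/32.
\]
Thus $A\ge P/32$. Also $\Gamma\le q^2P$.

Fix a scale $\ell$. Let $M_r$ consist of the pairs received in round $r$ that have final scale $\ell$ and are still active. Let $y_0$ be the minimizer before round $r$. Let $F_r$ consist of the pairs $e\in M_1\cup\dots\cup M_{r-1}$ such that $|t_e(y)-t_e(y_0)|\ge3$ for some $y$ computed in round $r$.

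These sets satisfy the hypothesis of Lemma~\ref{lem:match}. Indeed, let $(u,v)\in M_r$, and let $y$ be the minimizer that caused the last doubling of its scale. Then $y(v)-y(u)\ge q\ell/4$. On the other hand $y_0(v)-y_0(u)\le0$, since the guess put $v$ before $u$. So the function $(y-y_0)/\ell$ differs by at least $q/4=6h$ between $u$ and $v$. It differs by less than $3$ across each edge of $G_r$. Hence $u$ and $v$ are at distance greater than $2h$ in $G_r$.

By Lemmas~\ref{lem:round} and~\ref{lem:gain}, the total size of the sets $F_r$, over all rounds and all scales, is $O(\Gamma\log N)=O(P\log^3N)$. Summing Lemma~\ref{lem:match} over the $O(\log N)$ scales gives
\[
P/32\le A=O\bigl(\lambda P\log^3N+\lambda^{-1}N\log^2N\bigr).
\]
Choose $\lambda$ to be a small enough constant multiple of $1/\log^3N$ that the first term contributes at most $P/64$. Then $P=O(N\log^5N)$.
\end{proof}

\begin{theorem}\label{thm:guesstime}
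Each round takes $\tilde O(N)$ time plus the time to solve $O(\log N)$ minimum-cost circulation problems, each with $O(N\log^6N)$ arcs and integer data polynomial in $N$.
\end{theorem}
\begin{proof}
Add a reference vertex to express the bounds $0\le y\le qN$ as difference constraints, and multiply $\Phi$ by $2^{\lceil\lg4N\rceil}$. Step 2 then minimizes a sum of terms $c\,(d-y(v)+y(u))^+$ subject to constraints $y(v)-y(u)\ge d$, where every $c$ and $d$ is an integer polynomial in $N$. This is the dual of the minimum-cost circulation problem with an arc $(u,v)$ of cost $-d$ for each term and each constraint. The capacity is $c$ for a term and infinite for a constraint. By Theorem~\ref{thm:guess} there are $O(qN\log^5N)$ arcs.

The constraints are satisfiable, so no cycle of constraint arcs has negative cost. Hence some optimal circulation has flow at most $U$ on every arc, where $U$ is the sum of the finite capacities. Replace each infinite capacity by $U+1$. This circulation remains optimal and saturates no constraint arc, so by complementary slackness every optimal dual solution still satisfies the constraints.
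\end{proof}

\section{A Sampling Algorithm for Repairing a Guess}\label{sec:repair}

In this section the guess is fixed, and arcs are inserted into a graph on $N=2^D\ge2$ vertices. The graph need not be acyclic. A \emph{cover} is a set of vertices containing at least one vertex of every inversion. We maintain vertex positions that never decrease along an arc, in such a way that few vertices leave their guessed positions as long as a small cover exists.

The \emph{home} of a vertex is its position in the guess, written as a $D$-bit string. An \emph{address} is a binary string of length at most $D$. We order addresses as the nodes of a binary search tree: $\alpha0\beta<\alpha<\alpha1\beta'$ for all strings $\alpha,\beta,\beta'$. On homes, this order agrees with the guess.

Every vertex starts at the top of the tree. At each node, sampled vertices move toward their homes. One that moves right takes along the vertices it can reach, and one that moves left takes along the vertices that can reach it. Sparser samples move first, so a large group of vertices usually prevails over a small one. A quota limits the work that any sampled vertex can cause. Propagating random priorities along paths is an idea of Cohen~\cite{Cohen}; sampled vertices were used for incremental cycle detection in~\cite{CFKR,BC}.

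The algorithm has an integer parameter $Q\ge1$ and consists of $S=2D(D+1)$ \emph{stages}. There is one stage of each \emph{type} $(d,j,b)$, where $0\le d<D$, $0\le j\le D$, and $b\in\{0,1\}$. We call $d$ the \emph{depth} of the stage. We number the stages from $1$ to $S$ by increasing $d$, then by decreasing $j$, then with $b=1$ before $b=0$.

Stage $s$, of type $(d,j,b)$, receives an \emph{input address} $a_s(v)$ for each vertex $v$, where $a_1(v)$ is the empty string. A vertex is \emph{open} at this stage if its input address has length $d$. The stage \emph{claims} some open vertices. It sets $a_{s+1}(v)=a_s(v)b$ if $v$ is claimed and $a_{s+1}(v)=a_s(v)$ otherwise. Thus input addresses at depth $d$ have length at most $d+1$.

A vertex becomes \emph{stray} at stage $s$, permanently, as soon as $a_s(v)$ fails to be a prefix of its home of length at least $d$. We extend this definition to $s=S+1$ by taking $d=D$. The \emph{final address} of $v$ is $a(v)=a_{S+1}(v)$. A vertex is \emph{wild} if it is stray at $S+1$, that is, if its final address has ever differed from its home. Otherwise it is \emph{tame}.

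At the outset, each vertex whose home has $b$ as its $(d+1)$st bit becomes a \emph{root} of stage $s$ with probability $2^{-j}$. These choices are independent over all vertices and stages. Each claim has an \emph{owner}, which is a root of the stage. Each root keeps a \emph{record}, the set of vertices it has ever owned at this stage. A root is \emph{live} until the stage kills it.

After an arc is inserted we update the stages in order. Each stage is given the vertices whose input addresses differ from their values before the insertion; we call these vertices \emph{changed}. The following steps describe a stage with $b=1$. A stage with $b=0$ does the same in the reversed graph. The steps use a set $X$ of vertices to be examined. To \emph{kill} a root, we cancel all its claims and add the vertices it owned to $X$.

\step{Step 1 (cancel claims)} Let $X$ consist of the changed vertices and the head of the new arc. Cancel any claim on a changed vertex. Kill every live root that is now stray at this stage.

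\step{Step 2 (search)} While $X$ is nonempty, delete a vertex $c$ from $X$. If $c$ is open and unclaimed, look for a live root $z$ such that either $z=c$, or $z$ owns a predecessor of $c$ with the same input address as $c$. If there is one, claim $c$ with owner $z$, add $c$ to the record of $z$, and add the successors of $c$ to $X$. If the record of $z$ now has more than $Q2^j$ vertices, kill $z$.

\step{Step 3 (pass on changes)} Update $a_{s+1}$, and give the next stage the list of vertices at which it has changed.

\smallskip
To initialize the algorithm, we run these steps on the empty graph with all vertices regarded as changed. In the proofs we treat the case $b=1$ whenever the other case is symmetric.

\begin{theorem}\label{thm:repair}
After every update, $a_s(u)\le a_s(v)$ for every arc $(u,v)$ and every $s\le S+1$. At each stage, every open live root is claimed. If $z$ owns $c$ at a stage $s$ of type $(d,j,b)$, at any time after Step 1, then $z$ and $c$ have the same input address $\alpha$, and the home of $z$ begins with $\alpha b$. Moreover, $z\reach c$ if $b=1$ and $c\reach z$ if $b=0$.
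\end{theorem}
\begin{proof}
We use induction on the updates and, within an update, on $s$. Suppose a claim of $z$ on $c$ survives Step 1. Then $c$ still has its old input address $\alpha$, and $z$ is not stray, so $a_s(z)$ is $\alpha$ or $\alpha1$. Since $z\reach c$, we have $a_s(z)\le a_s(c)$, so $a_s(z)=\alpha$. Each claim made in Step 2 has the stated properties by construction.

Call an open unclaimed vertex \emph{pending} if it is a live root or has a claimed predecessor with the same input address. No vertex was pending before the update. A vertex pending after Step 1 must therefore have changed, lost its claim, or be the head of the new arc, so it is in $X$. Step 2 keeps all pending vertices in $X$. It terminates because each root is killed at most once. Thus no vertex is pending at the end.

Now let $(u,v)$ be an arc. If $u$ is unclaimed, then $a_{s+1}(u)=a_s(u)\le a_s(v)\le a_{s+1}(v)$. Suppose $u$ is claimed and has input address $\alpha$. If $a_s(v)=\alpha$, then $v$ is claimed too. Otherwise $a_s(v)\ge\alpha1$, because $\alpha1$ immediately follows $\alpha$ among the addresses of length at most $d+1$. In both cases $a_{s+1}(u)\le a_{s+1}(v)$.
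\end{proof}

We next bound the number of wild vertices. Fix a sequence of insertions, and let $C$ be a cover of the resulting graph. Then $C$ is also a cover at all earlier times. For $0\le d<D$, let $E_d$ be the set of pairs $(c,\alpha)$ such that $\alpha$ has length $d$ and is at some time the input address of $c$ at a stage of depth $d$. In that case $\alpha$ is also the input address of $c$ at the first stage of depth $d$. So $E_d$ depends only on the roots chosen at smaller depths.

\begin{lemma}\label{lem:visits}
For every $d$, $\E|E_d|\le N+2SQ|C|$.
\end{lemma}
\begin{proof}
We have $|E_0|=N$. Each pair $(c,\alpha b)\in E_{d+1}$ arises from $(c,\alpha)\in E_d$. Hence $|E_{d+1}|-|E_d|$ is at most the number of pairs $(c,\alpha)$ for which both $(c,\alpha0)$ and $(c,\alpha1)$ are in $E_{d+1}$.

For such a pair, $c$ has had owners $z_0$ and $z_1$ at depth $d$ whose homes begin with $\alpha0$ and $\alpha1$, respectively. By Theorem~\ref{thm:repair}, $z_1\reach c\reach z_0$ in the final graph. So $(z_1,z_0)$ is an inversion, and one of these owners is in $C$. Charge the pair to the entry for $c$ in the record of that owner. The entry determines $\alpha$, so it is charged only once. At each stage, the records of the roots in $C$ have expected total size at most $|C|2^{-j}(Q2^j+1)\le2Q|C|$. Summing over the stages gives the lemma.
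\end{proof}

\begin{theorem}\label{thm:wild}
The expected number of wild vertices is at most $7S^2|C|+2SN/Q$.
\end{theorem}
\begin{proof}
Let stage $s$ have type $(d,j,1)$, and let the home of $z$ begin with $\alpha1$, where $\alpha$ has length $d$. Say that $c$ \emph{loads} $z$ at stage $s$ if at some time $z\reach c$ and $a_s(c)=\alpha$. Call $z$ \emph{heavy} at stage $s$ if more than $Q2^j$ vertices load it, whether or not it is a root. The definitions for $b=0$ are symmetric.

For $1\le s\le S+1$, let $Z_s$ consist of $C$, the vertices that are ever stray at $s$, and the vertices that are heavy at some stage numbered at most $s$. This set depends only on the roots of the stages before $s$. A vertex stray at $s$ is stray at $s+1$, so $Z_s\subseteq Z_{s+1}$. No vertex is heavy at a stage with $j=D$. In particular $Z_1=C$. The set $Z_{S+1}$ contains all wild vertices.

We use two observations. First, suppose $z\notin Z_s$ is a root of a stage $s$ of type $(d,j,1)$, and its home begins with $\alpha1$. Every vertex in its record loads it, so it is never killed. By Theorem~\ref{thm:repair}, $a_{s+1}(z)=\alpha1$ at all times. Since addresses do not decrease along arcs,
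\begin{equation}\label{eq:shield}
\text{whenever $z\reach c$, we have $a_{s'}(c)\ne\alpha$ at every later stage $s'$ of depth $d$.}
\end{equation}
For a stage with $b=0$, the same holds with $c\reach z$. Second, if the members of a fixed list are sampled independently with probability $p$, then the expected length of the longest prefix with no sampled member is at most $1/p$.

\emph{New stray vertices.} Suppose stage $s$ has depth $d$, and $z\notin Z_s$ is at some time stray at $s+1$. Then either stage $s$ appended the wrong bit to the address of $z$, or $s$ is the last stage of depth $d$ and $a_{s+1}(z)$ has length $d$. The latter is impossible: $z$ is a root of one of the two stages of depth $d$ with $j=0$, and by the first observation it leaves that stage with an address of length $d+1$.

So suppose stage $s$ has type $(d,j,1)$ and claims $z$, although the home of $z$ begins with $\alpha0$, where $\alpha=a_s(z)$. The owner $x$ has a home beginning with $\alpha1$, and $x\reach z$. Thus $(x,z)$ is an inversion. Since $z\notin C$, we have $x\in C$.

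For $x\in C$ with home beginning with $\alpha1$, let $k(x)$ count the vertices $z\notin Z_s$ with home beginning with $\alpha0$ such that at some time $x\reach z$ and $a_s(x)=\alpha$. We claim that $\E\,k(x)\le2^{j+1}$. This is immediate if $j=D$. Otherwise stage $s-1$ has the same depth, the opposite bit, and sampling probability at least $2^{-j-1}$. Condition on the roots of the stages before $s-1$. List the vertices $z\notin Z_{s-1}$ with home beginning with $\alpha0$ that $x$ eventually reaches, in order of the time at which it first reaches them. Once $x$ reaches a listed root of stage $s-1$, we have $a_s(x)\ne\alpha$ from then on, by~\eqref{eq:shield}. So $k(x)$ counts only vertices in the longest prefix containing no such root. The claim follows from the second observation.

The vertex $x$ is a root of stage $s$ with probability $2^{-j}$, independently of $k(x)$. Hence the expected number of vertices outside $Z_s$ that are ever stray at $s+1$ is at most $2|C|$.

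\emph{New heavy vertices.} Let stage $s$ have type $(d,j,1)$ with $j<D$. Then stage $s-2$ has type $(d,j+1,1)$. Condition on the roots of the stages before $s-2$; this fixes $E_d$ and $Z_{s-2}$. For each $(c,\alpha)\in E_d$, list the vertices $z\notin Z_{s-2}$ with home beginning with $\alpha1$ that eventually reach $c$, in order of the time at which they first do so. By~\eqref{eq:shield}, if $z$ or an earlier member of the list is a root of stage $s-2$, then $c$ does not load $z$ at stage $s$. So $c$ loads at most $2^{j+1}$ members of the list in expectation. A heavy vertex is loaded by more than $Q2^j$ vertices. Hence the expected number of vertices outside $Z_{s-2}$ that are heavy at stage $s$ is at most $2\,\E|E_d|/Q$.

Summing both bounds over the stages and applying Lemma~\ref{lem:visits} gives
\[
\E|Z_{S+1}|\le|C|+2S|C|+\frac{2S}{Q}\bigl(N+2SQ|C|\bigr)\le7S^2|C|+\frac{2SN}{Q}.\qedhere
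\]
\end{proof}

\begin{theorem}\label{thm:repairtime}
For any sequence of insertions, the expected total number of address changes is $O(QN\log^5N)$. If all degrees are at most three, the expected total time is $O(QN\log^6N)$.
\end{theorem}
\begin{proof}
Let $R$ be the final total size of all records. Then $\E R\le2SQN$. Say that $c$ suffers a \emph{loss} when a root whose record contains $c$ is killed. There are at most $R$ losses.

We claim that in an update in which $c$ suffers no loss, the old value of each $a_s(c)$ is a prefix of the new value. We use induction on $s$. The induction step is immediate if $c$ was unclaimed at stage $s$. Suppose instead that $c$ had input address $\alpha$ and owner $z$, and that $b=1$. The root $z$ stays live, so after the update $a_s(c)\ge a_s(z)\ge\alpha$. By induction $a_s(c)$ begins with $\alpha$, so it is $\alpha$ or $\alpha1$. If it is $\alpha$, the claim on $c$ is not cancelled. In either case $a_{s+1}(c)$ is still $\alpha1$.

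Thus each $a_s(c)$ changes at most $D$ times between losses. The total number of changes is $O(SD(N+R))$, whose expectation is $O(QN\log^5N)$. A claim is cancelled only by a change or a loss, so the same bound holds for the number of claims. With bounded degrees, and with records stored in search trees, each change and each claim costs $O(\log N)$ time. Each of the $O(N)$ insertions costs a further $O(S)$.
\end{proof}

\section{A Recursive Algorithm for Topological Ordering}\label{sec:main}

Final addresses never decrease along an arc, but many wild vertices can share an address. We break these ties with a topological order of the subgraph induced by the wild vertices. This subgraph is small, and it only grows, so we can order it recursively. When it becomes too large we change the guess. Liu's incremental shortest-path algorithm~\cite{Liu} has a similar outline, recurring on a small set of flagged vertices and rebuilding periodically; it selects these vertices by an interior point method.

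We first treat graphs with $N_0\ge4$ vertices, where $N_0$ is a power of two, and with all degrees at most three. Let
\[
K=2^{\lceil\sqrt{\lg N_0\,\lg\lg N_0}\,\rceil}.
\]
An \emph{instance} of the algorithm has $N=N_0/K^i$ vertices for some $i$. It gives its vertices distinct \emph{labels}, which are lists compared lexicographically, and it reports the labels that change in each insertion. If $N\le K$, the instance runs a static topological sort after each insertion, and either reports a cycle or uses the positions as labels.

If $N>K$, the instance plays a single game of Section~\ref{sec:guess} over its whole lifetime, which is divided into \emph{phases}. Each phase has its own copy of the repair algorithm, which uses the current guess, fresh random roots, and $Q=8SK$. Each phase also has its own \emph{child}, an initially arcless instance with $N/K$ vertices. The label of a vertex $v$ is
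\[
\begin{cases}
(a(v),\,0,\,\text{the label of $v$ in the child})&\text{if $v$ is wild,}\\
(a(v),\,-1)&\text{if $v$ is tame and its home ends in $1$,}\\
(a(v),\,+1)&\text{if $v$ is tame and its home ends in $0$.}
\end{cases}
\]
A label occupies $O(\log N_0)$ words. We insert an arc as follows, stopping if a cycle is reported.

\step{Step 1 (repair)} Give the arc to the repair algorithm.

\step{Step 2 (change phase)} While more than $N/K$ vertices are wild, do the following. Test the graph for a cycle, and report one if it exists. Find a maximal set $M$ of vertex-disjoint inversions. If $M$ is nonempty, give it to the guessing algorithm to obtain a new guess. Start a new phase, and give its repair algorithm all arcs inserted so far, in their original order.

\step{Step 3 (recur)} Assign each newly wild vertex to an unused vertex of the child. Insert into the child every arc between wild vertices that it does not yet have. If the child reports a cycle, report a cycle. Otherwise update the labels.

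\step{Step 4 (test order)} Examine the new arc and every arc incident to a vertex whose label has changed. If one of them does not lead from a smaller label to a larger one, report a cycle.

\begin{theorem}\label{thm:correct}
The algorithm reports a cycle exactly when the first one is created. Until then, the labels are distinct and increase along every arc.
\end{theorem}
\begin{proof}
We use induction on $N$. Two tame vertices have different addresses, two wild vertices have different labels in the child, and a tame and a wild vertex differ in the second entry. So the labels are distinct.

Suppose the graph is acyclic. Then Steps 2 and 3 report nothing. For an arc $(u,v)$, Theorem~\ref{thm:repair} gives $a(u)\le a(v)$, so it suffices to consider equality. If both ends are wild, the child orders them correctly. Otherwise one end $z$ is tame, and the other end $c$ is wild and has the home of $z$ as its address. Then $c$ is claimed at a stage of depth $D-1$, by an owner whose home is $a(c)$. This owner is $z$. If the home of $z$ ends in $1$, then $z\reach c$, so by acyclicity the arc is $(z,c)$. If it ends in $0$, the arc is $(c,z)$. In both cases the second entries of the labels are in the right order. Hence Step 4 reports nothing either.

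If the new arc creates a cycle and neither Step 2 nor Step 3 reports it, the labels fail to increase along some arc of the cycle. This arc is new or has an end whose label changed, so Step 4 finds it.
\end{proof}

\begin{lemma}\label{lem:greedy}
In an acyclic graph with $N$ vertices and $O(N)$ arcs, a maximal set of vertex-disjoint inversions can be found in $O(N\log N)$ time.
\end{lemma}
\begin{proof}
We process the vertices in decreasing order of home. Call a vertex \emph{eligible} if it is neither processed nor matched. In a copy of the graph, we delete an ineligible vertex whenever it has no remaining successor. The remaining vertices are then exactly those that reach an eligible vertex. Each remaining vertex that has a remaining successor points to one, and it changes its pointer only when that successor is deleted. The pointers form a forest in which every tree has an eligible root.

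To process $x$, first make it ineligible and carry out the resulting deletions. If $x$ is unmatched and remains, match it to the root $x'$ of its tree, which becomes ineligible. Then $(x,x')$ is an inversion. If $x$ is unmatched and has been deleted, it reaches no unmatched vertex with a smaller home. So the final set is maximal.

Each arc becomes a pointer at most once. The dynamic trees of Sleator and Tarjan~\cite{ST} support linking, cutting, and finding a root in $O(\log N)$ time each, which gives the bound.
\end{proof}

\begin{lemma}\label{lem:phases}
The expected number of phases of an instance is $O(K\log^9N)$.
\end{lemma}
\begin{proof}
Take as the hidden order any topological order of the last acyclic graph in the input sequence. Step 2 computes inversions only in acyclic graphs, so every nonempty $M$ is a legal answer in the game.

Let $\kappa=N/(28S^2K)$. Consider a phase, and condition on everything that happens before its roots are chosen. Let $\sigma$ be the longest prefix of the input whose graph is acyclic and has a cover of size at most $\kappa$ for the guess of this phase. Call the phase \emph{lucky} if its repair algorithm, run on $\sigma$, makes at most $N/K$ vertices wild. By Theorem~\ref{thm:wild}, the expected number of such vertices is at most $7S^2\kappa+2SN/Q=N/(2K)$. So the phase is lucky with probability at least $1/2$.

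Suppose a lucky phase is followed by another phase. When it ends, the graph is acyclic and the input has gone beyond $\sigma$, so there is no cover of size at most $\kappa$. The vertices in a maximal set of disjoint inversions form a cover, so $|M|>\kappa/2$. By Theorem~\ref{thm:guess}, there are at most $1+O(N\log^5N/\kappa)=O(K\log^9N)$ lucky phases. The expected number of phases is at most twice this bound.
\end{proof}

\begin{lemma}\label{lem:time}
Let $\gamma_0=\gamma(cN_0\log^6N_0)$ for a sufficiently large constant $c$. The expected total time of the algorithm is $N_0\gamma_0\,2^{O(\sqrt{\log N_0\log\log N_0})}$.
\end{lemma}
\begin{proof}
Let $T(N)$ be the largest expected time of an $N$-vertex instance over all fixed inputs, including initialization and reporting of labels. If $N\le K$, then $T(N)=O(KN)$.

Otherwise consider one phase, conditioned on the earlier ones. The input to its child is determined by the input to the instance, the guesses, and the roots chosen by the instance. In particular, it does not depend on the random choices of the child. So the child takes at most $T(N/K)$ expected time. By Theorems~\ref{thm:guesstime} and~\ref{thm:repairtime} and Lemma~\ref{lem:greedy}, guessing, repairing, and finding inversions take $\tilde O((K+\gamma_0)N)$ expected time in the phase.

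After the start of the phase, a label changes only when its vertex becomes wild, changes address, or changes label in the child. Each change costs $O(\log N_0)$ time in Steps 3 and 4. By Lemma~\ref{lem:phases}, for some $L=\log^{O(1)}N_0$ with $L\ge2$,
\[
T(N)\le KL\bigl(T(N/K)+(K+\gamma_0)N\bigr).
\]
The recursion has $r\le\lg N_0/\lg K$ levels, so $T(N_0)=O(L^rK(K+\gamma_0)N_0)$. Both $L^r$ and $K$ are $2^{O(\sqrt{\log N_0\log\log N_0})}$.
\end{proof}

\begin{theorem}\label{thm:main}
There is a randomized algorithm that reports the first insertion that creates a cycle and, until then, maintains a list of the vertices in topological order, with comparisons in $O(1)$ time. It is always correct. On any fixed sequence of $m$ insertions its expected total time is
\[
m\cdot e^{O(\log^{3/4}m\,\log\log m)}.
\]
\end{theorem}
\begin{proof}
We first reduce the degrees. Represent each vertex $v$ by a path, initially consisting of $v$ alone. To insert $(v,w)$, append an unused vertex $x$ to the path of $v$, prepend an unused vertex $x'$ to the path of $w$, and add the arc $(x,x')$. All degrees are at most three. Arcs from other paths enter the path of $v$ before $v$, and arcs to other paths leave it after $v$. So the construction preserves acyclicity and reachability among the original vertices. It uses $n+2m$ vertices, and we round this number up to a power of two, $N_0=O(m)$. Now apply Theorem~\ref{thm:correct} and Lemma~\ref{lem:time}.

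Keep the original vertices in a balanced search tree ordered by label. Keep them also in the list structure of Dietz and Sleator~\cite{DS}, which supports insertion next to a given item, deletion, and comparison in $O(1)$ time. After each arc insertion, delete from both structures all vertices whose labels changed, and then reinsert them, using the tree to find their places. This costs $O(\log^2m)$ time per label change, which the stated bound absorbs.
\end{proof}

\section{Simple Extensions}\label{sec:ext}

The algorithm can return the cycle that it detects, since one depth-first search finds it in $O(m)$ time. If only cycle detection is wanted, the answers do not depend on the random choices, so the time bound also holds when insertions are chosen in response to earlier answers.

We can allow vertex insertions, and $n$ and $m$ need not be known. We reserve isolated vertices for future use. Whenever the reserve runs out, we double $N_0$, restart, and reinsert all arcs. The time bounds of the successive runs grow geometrically, so Theorem~\ref{thm:main} still holds.

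Our last extension concerns the number of times a vertex is moved to a new place in the list. Ramalingam and Reps~\cite{RR} showed that $\Omega(n\log n)$ moves can be forced. Haeupler et al.~\cite{HKMST} proved a lower bound of $\Omega(n\sqrt m)$ for algorithms that move only vertices lying between the ends of the new arc. Without that restriction, an almost-linear number of moves suffices at every density.

\begin{theorem}
For any fixed sequence of insertions, a topological order can be maintained in expected polynomial time with an expected total of $n\,2^{O(\sqrt{\log n\log\log n})}$ vertex moves.
\end{theorem}
\begin{proof}
Run the algorithm without reducing the degrees, so that $N_0=O(n)$. The degree bound was used only to bound running times, and these remain polynomial. A vertex moves only when its label changes. Let $B(N)$ be the largest expected number of label changes in an $N$-vertex instance. If $N\le K$, there are at most $N^2$ insertions, so $B(N)\le K^2N$. Otherwise Theorem~\ref{thm:repairtime} and Lemma~\ref{lem:phases} give $B(N)\le KL(B(N/K)+KN)$ with $L=\log^{O(1)}n$. We solve this recurrence as in Lemma~\ref{lem:time}.
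\end{proof}

\section{Maintenance of Strong Components}\label{sec:scc}

If insertions continue after a cycle appears, the goal is to order the strong components so that every arc between two components leads forward. Chen et al.~\cite{CKLMP} give a deterministic algorithm that explicitly maintains the strong components, without an order, in $m\cdot e^{O(\log^{167/168}m\,\log\log m)}$ total time. We use it to reduce the problem to the acyclic case.

Each component has a \emph{representative} vertex. We write $r(v)$ for the representative of the component containing $v$; initially $r(v)=v$. Besides the given graph $G$, we maintain an auxiliary graph $G'$ on the same vertices. No arc is ever deleted from $G'$, and we order $G'$ by Theorem~\ref{thm:main}. We insert an arc into $G$ as follows.

\step{Step 1 (merge components)} Update the strong components. If several of them merge, give the new component the representative of one with the most vertices, and update $r$ on the vertices of the others.

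\step{Step 2 (copy arcs)} Consider the new arc and every arc of $G$ with an end whose representative changed. For each such arc $(x,y)$ with $r(x)\ne r(y)$, insert $(r(x),r(y))$ into $G'$ unless it is already present.

\begin{theorem}
The graph $G'$ stays acyclic, and its order, restricted to the current representatives, is a topological order of the strong components of $G$. The expected total time is $m\cdot e^{O(\log^{167/168}m\,\log\log m)}$.
\end{theorem}
\begin{proof}
If $(u,v)$ is an arc of $G'$, then $u\reach v$ in $G$. So an arc that closed a cycle in $G'$ would join two vertices of the same current component of $G$. Step 2 inserts no such arc, so $G'$ is acyclic. For each arc $(x,y)$ of $G$ between different components, $G'$ contains $(r(x),r(y))$. Hence the order of the representatives is topological.

Each change of $r(v)$ at least doubles the size of the component containing $v$. Thus each arc of $G$ is considered at most $1+2\lg n$ times, and $G'$ receives $O(m\log n)$ arcs. Their sequence is determined by the input, so Theorem~\ref{thm:main} applies. We keep only the current representatives in its search tree and list. The bound for maintaining the components dominates the total time.
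\end{proof}

\section{Concluding Remarks}\label{sec:conc}

We have shown that a topological order of the vertices, or of the strong components, can be maintained explicitly in $m^{1+o(1)}$ expected time. When $m$ is very close to $n^2$, the $O(n^2\log n)$ algorithm of~\cite{BFGT} is still faster. The algorithms of that paper are also deterministic and far simpler to implement.

Our time bound for ordering needs the insertions to be independent of the random roots. An adversary who learned the roots of the sparse stages might use a few of them to displace many vertices. The analysis in Section~\ref{sec:guess} holds against any opponent, so the main obstacle to a deterministic algorithm is to replace the sampling in Section~\ref{sec:repair}.

It also remains open whether $\tilde O(m)$ time is possible. By Lemma~\ref{lem:time}, a near-linear-time algorithm for static minimum-cost flow would reduce our bound to $m\,2^{O(\sqrt{\log m\log\log m})}$. To go further with this approach one would have to avoid losing a polylogarithmic factor at each level of the recursion.

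\end{document}
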